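\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\vr}{\varrho}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\de}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ls}{L_{2,\sigma}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\title[Inviscid limit for density patches and vortex sheets]{Uniform stability and inviscid limit for density patches and vortex sheets in incompressible viscous flows}
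\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inhomogeneous incompressible Navier-Stokes system in dimensions two and three, on a torus or in a bounded domain with analytic no-slip walls. The density takes two arbitrary positive values on the two sides of an analytic interface. The initial velocity is analytic on each side. It may be large and may have a tangential jump. On a time interval independent of the viscosity $\mu$, we prove that the finite energy weak solution is unique, and that it obeys regularity and stability estimates which are uniform in $\mu$. As $\mu\to0$, it converges to a solution of the two-fluid Euler system. The velocity converges in $L_2$ at the optimal rate $\mu^{1/4}$, and the interface at the rate $\mu^{1/2}$.

No surface tension and no sign condition on the pressure are needed. When the two densities are equal, this shows that the motion of an analytic vortex sheet is the vanishing viscosity limit of the classical Navier-Stokes equations.
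\end{abstract}

\maketitle
\noindent{\bf AMS subject classification: 35Q30, 35Q31, 76D10, 76B47}

\section{Introduction}\label{sec:intro}

This paper is about the behavior, for small viscosity $\mu>0$, of the system
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
\vr_t+v\cdot\nabla\vr=0&\text{in }(0,T)\times\Omega,\\[1ex]
\vr v_t+\vr v\cdot\nabla v-\mu\Delta v+\nabla P=\vr g&\text{in }(0,T)\times\Omega,\\[1ex]
\div v=0&\text{in }(0,T)\times\Omega.
\end{array}\right.
\end{equation}
Here $\vr$, $v$ and $P$ are the density, velocity and pressure of an incompressible fluid, and the gravity $g$ is a constant vector, possibly zero. The fluid fills a smooth connected open subset $\Omega$ of a flat torus $\T^d$, $d=2,3$. This covers bounded domains of $\R^d$, periodic channels and the torus itself. We impose
\begin{equation}\label{ic}
v|_{\de\Omega}=0,\qquad v|_{t=0}=v_0,\qquad \vr|_{t=0}=\vr_0=\alpha_1\chi_{A_1}+\alpha_2\chi_{A_2},
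\end{equation}
where $\alpha_1,\alpha_2>0$, and $A_1,A_2$ are the two sides of a compact hypersurface $\Gamma\subset\Omega$.

By a \emph{finite energy weak solution} we mean a distributional solution of the conservative form of \eqref{sys}--\eqref{ic} such that $\vr$ lies between $\alpha_1$ and $\alpha_2$, $v\in L_\infty(0,T;L_2)\cap L_2(0,T;H^1_0)$ and, for a.e.\ $t$,
$$
\frac12\|\sqrt\vr\,v(t)\|_2^2+\mu\int_0^t\|\nabla v\|_2^2\le\frac12\|\sqrt{\vr_0}\,v_0\|_2^2+\int_0^t\!\!\int_\Omega\vr g\cdot v.
$$
Such solutions exist for all time, see P.-L. Lions \cite{PLL}, who asked whether the interface stays regular. For fixed $\mu$, this \emph{density patch problem} now has a rich theory \cite{DM0,DM1,GGJ,LZ}, and in the plane uniqueness has reached the energy level \cite{HSWZ,Vio,HW}. R. Danchin, P.B. Mucha and T. Piasecki \cite{DMP} proved stability with respect to the data, even with vacuum. They work in Lagrangian coordinates, and their constants depend on the norm of $\nabla v$ in $L_1(0,T;L_\infty)$.

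\medbreak
These results do not describe a patch at high Reynolds number. The formal limit $\mu\to0$ is the two-fluid Euler system
\begin{equation}\label{euler}
\left\{\begin{array}{ll}
\alpha_j(v_t+v\cdot\nabla v)+\nabla P=\alpha_jg,\quad\div v=0&\text{in }A_j(t),\ j=1,2,\\[1ex]
[P]=0,\quad[v\cdot n]=0&\text{on }\Gamma(t),\\[1ex]
v\cdot n=0&\text{on }\de\Omega,
\end{array}\right.
\end{equation}
where brackets denote jumps and $\Gamma(t)$ moves with normal speed $v\cdot n$. The tangential acceleration jumps by $-[1/\vr]\nabla_{\rm tan}P$. Hence the interface generally turns at once into a \emph{vortex sheet}, even if $v_0$ is smooth, and no Lipschitz bound on $v$ can be uniform in $\mu$.

Because of the Kelvin-Helmholtz and Rayleigh-Taylor instabilities, \eqref{euler} is ill-posed in Sobolev spaces \cite{CO,Ebin}. It was solved locally in time for analytic data by C. Sulem, P.-L. Sulem, C. Bardos and U. Frisch \cite{SSBF} for equal densities, and by C. Sulem and P.-L. Sulem \cite{SS} for different ones. Analyticity is the natural assumption here: a planar sheet with nonvanishing strength and mild regularity is automatically analytic \cite{Leb,Wu}, see also \cite{KL}.

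To our knowledge, it has remained open whether these solutions are limits of viscous flows, even for $\alpha_1=\alpha_2$ and $d=2$, apart from symmetric configurations such as flat or circular sheets. For planar sheets of one sign, a subsequence of the viscous flows converges to some weak solution of the Euler equations \cite{Del,Maj}. But the energy inequality cannot identify this limit, since even the flat sheet generates infinitely many admissible weak solutions \cite{Sze}. R. Caflisch and M. Sammartino \cite{CS} derived the equations of the viscous layer around a sheet. Convergence to a sheet has been proved for thin \emph{inviscid} layers of vorticity \cite{BP,CLS}.

For variable density, the inviscid limit is known for regular densities in the absence of walls \cite{D}, and conditionally in other situations \cite{SW,WYZ}. It is also known for a single fluid with a free surface under the Taylor sign condition \cite{MR}, where the velocity remains uniformly Lipschitz. The closest theory is that of a homogeneous fluid along a fixed no-slip wall. There, convergence for analytic data in a half-space is due to M. Sammartino and R. Caflisch \cite{SC}. We refer to \cite{KVW,Mae,NN,WWZ} for other proofs and extensions, and to \cite{BNNT} for planar bounded domains.

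\medbreak
Our goal is to prove that \eqref{sys} converges to \eqref{euler} for general analytic data, and to obtain stability estimates that survive in the limit.

We assume that $\Sigma:=\Gamma\cup\de\Omega$ is analytic, in the sense that there is a real analytic function $\psi$ near $\overline\Omega$ with
\begin{equation}\label{psi}
\psi>0\ \text{in }A_1,\qquad\psi<0\ \text{in }A_2,\qquad\psi=0\ \text{ and }\ N:=\nabla\psi\neq0\ \text{on }\Sigma.
\end{equation}
Either of $\Gamma$ and $\de\Omega$ may be empty (if $\Gamma=\emptyset$, we take $\alpha_1=\alpha_2$). Let $Z_1,\dots,Z_{n_0}$ be the list of the \emph{conormal} vector fields
$$
\psi\de_i\quad\text{and}\quad Z_{ij}:=N_i\de_j-N_j\de_i,\qquad1\le i,j\le d,
$$
all of which are tangent to $\Sigma$. For a word $I=(i_1,\dots,i_m)$, we put $|I|=m$ and $Z^I=Z_{i_1}\cdots Z_{i_m}$. We set $\Omega':=A_1\cup A_2$, $H:=H^4(\Omega')$ and
$$
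\|v_0\|_{(r)}:=\sum_I\frac{r^{|I|}}{|I|!}\|Z^Iv_0\|_H.
$$
By the Cauchy estimates, this is finite for some $r>0$ if $v_0$ is analytic up to the boundary in $A_1$ and in $A_2$. We take $v_0$ in $\Ls$, the orthogonal complement of $\nabla H^1(\Omega)$ in $L_2$. Thus its tangential part may jump across $\Gamma$ and need not vanish on $\de\Omega$.

\medbreak
Lagrangian coordinates degenerate as $\mu\to0$, because the two fluids slide on each other. We shall follow the motion only in the direction $N$, by setting
\begin{equation}\label{X}
x=X(t,y)=y+\eta(t,y)N(y),\qquad F:=\nabla_yX=\Id+\eta\nabla^2\psi+N\otimes\nabla\eta,\qquad J:=\det F.
\end{equation}
The new unknowns are
$$
u=v\circ X,\qquad Q=P\circ X,\qquad V=JF^{-1}u.
$$
By the Piola identity, $v\in\Ls$ if and only if $V\in\Ls$. By Cramer's rule, the $i$-th component of $JF^{-1}N$ is the determinant of $F$ with its $i$-th column replaced by $N$. It therefore does not depend on $\nabla\eta$, and
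$$
a(y,\eta):=\psi^2+N\cdot JF^{-1}N
$$
is a polynomial in $\eta$ with analytic coefficients. Moreover $a(y,0)=\psi^2+|N|^2>0$ on $\overline\Omega$. We choose $\eta$ by requiring
\begin{equation}\label{eta}
\int_0^\eta a(y,s)\,ds=\theta:=\cT(N\cdot V),\qquad\text{where }\ \cT f(t):=\int_0^tf(s)\,ds.
\end{equation}

This choice has two consequences. First, $\div V=0$ gives
$$
\de_j(N\cdot V)=\sum_iZ_{ij}V_i+\de_jN\cdot V.
$$
Hence
\begin{equation}\label{Theta}
(\theta,\nabla\theta)=\Theta:=\cT\cL V,\qquad\cL V:=\Bigl(N\cdot V,\ \bigl(\textstyle\sum_iZ_{ij}V_i+\de_jN\cdot V\bigr)_{1\le j\le d}\Bigr).
\end{equation}
By the implicit function theorem, $\eta$ and $F$ are analytic functions of $(y,\Theta)$ for small $\Theta$, equal to $0$ and $\Id$ at $\Theta=0$. So \emph{the full gradient of $X$ involves only conormal derivatives of $V$.}

Second, we have $(v_t+v\cdot\nabla v)\circ X=u_t+c\cdot\nabla u$ with $c:=F^{-1}(u-X_t)$. Since $a\eta_t=N\cdot V$,
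\begin{equation}\label{c}
c=\frac VJ-\frac{N\cdot V}{a}F^{-1}N,\qquad c\cdot N=\frac{\psi^2}{Ja}\,N\cdot V.
\end{equation}
We insert this in the identity
$$
(\psi^2+|N|^2)\,c\cdot\nabla=\psi^2c\cdot\nabla+\sum_{i,j}N_ic_jZ_{ij}+(c\cdot N)\,N\cdot\nabla
$$
and find analytic vector functions $\gamma_k$ such that
\begin{equation}\label{transport}
c\cdot\nabla=\sum_k\bigl(\gamma_k(y,\Theta)\cdot V\bigr)Z_k.
\end{equation}
So \emph{the convection term contains no normal derivative.} In particular, $\vr\circ X=\vr_0$.

Let $\Delta_X:=\sum_i\bigl(\sum_j(F^{-1})_{ji}\de_j\bigr)^2$ be the Laplacian in the new coordinates. After multiplication by $F^T$, the momentum equation becomes
\begin{equation}\label{sys:V}
\vr_0V_t-\mu\Delta V+\nabla Q=\vr_0\cR(V)+\mu\cD(V),\qquad V\in\Ls,\qquad V|_{t=0}=v_0,
\end{equation}
where $u=J^{-1}FV$ and
\begin{equation}\label{RD}
\cR(V):=V_t-F^T(u_t+c\cdot\nabla u-g),\qquad\cD(V):=F^T\Delta_Xu-\Delta V.
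\end{equation}
For $\mu>0$ we add the condition $V|_{\de\Omega}=0$. For $\mu=0$ and $Q\in H^1(\Omega)$, \eqref{sys:V} is System \eqref{euler} in the new coordinates.

\medbreak
Our main result reads as follows.

\begin{thm}\label{thm:main}
Let $d=2,3$ and assume \eqref{psi}. Let $\alpha_1,\alpha_2,r,M>0$ and $g\in\R^d$. There exist $T>0$ and constants $C$, $C_k$, independent of $\mu$, with the following property.

For all $v_0\in\Ls$ with $\|v_0\|_{(r)}\le M$ and all $\mu\in[0,1]$, there is a solution $(\vr^\mu,v^\mu,P^\mu)$ on $[0,T]$, with data $(\vr_0,v_0)$, of \eqref{sys}--\eqref{ic} if $\mu>0$ and of \eqref{euler} if $\mu=0$. The associated maps $X^\mu(t)=y+\eta^\mu(t)N$ are homeomorphisms of $\Omega$ with $\|\nabla X^\mu-\Id\|_\infty\le1/2$ and $\vr^\mu\circ X^\mu=\vr_0$. With $u^\mu:=v^\mu\circ X^\mu$, the following holds for $t\in(0,T]$.
\begin{enumerate}
\item[(i)] \emph{Uniform regularity.} For every word $I$,
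$$
\|Z^I\eta^\mu(t)\|_\infty+t^{1/8}\|Z^Iu^\mu(t)\|_\infty\le C^{|I|+1}|I|!\,.
$$
If $\mu>0$, then also $\|\nabla v^\mu(t)\|_2\le C\mu^{-1/4}t^{-3/8}$.
\item[(ii)] \emph{Uniform stability.} If $\tilde v_0$ is another such initial velocity, then
$$
\|(u^\mu-\tilde u^\mu)(t)\|_2+\|(X^\mu-\tilde X^\mu)(t)\|_{1,\infty}\le C\|v_0-\tilde v_0\|_{(r)}.
$$
\item[(iii)] \emph{Convergence.} For every $k\ge0$,
$$
\|(u^\mu-u^0)(t)\|_2+\|(X^\mu-X^0)(t)\|_{1,2}\le C\mu^{1/4},\qquad\|(\eta^\mu-\eta^0)(t)\|_{C^k(\Gamma)}\le C_k\mu^{1/2}.
$$
\item[(iv)] \emph{Uniqueness.} If $\mu>0$, every finite energy weak solution with the same data coincides with $(\vr^\mu,v^\mu)$ on $[0,T]$.
\end{enumerate}
\end{thm}

In the Eulerian frame, this yields:

\begin{cor}\label{cor:eul}
Under the same assumptions, all finite energy weak solutions $(\vr^\mu,v^\mu)$ of \eqref{sys}--\eqref{ic} with $\mu\in(0,1]$ satisfy
\begin{equation}\label{rate}
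\sup_{t\le T}\Bigl(\|(v^\mu-v^0)(t)\|_2^2+\|(\vr^\mu-\vr^0)(t)\|_1\Bigr)+\mu\int_0^T\|\nabla v^\mu\|_2^2\,dt\le C\sqrt\mu.
\end{equation}
The rate for the velocity is optimal at every positive time at which $v^0$ has a jump or slips along the wall. Indeed, with $\Gamma^0(t):=X^0(t,\Gamma)$,
\begin{equation}\label{lower}
\|(v^\mu-v^0)(t)\|_2\ge C^{-1}\mu^{1/4}t^{3/8}\Bigl(\|[v^0(t)]\|^2_{L_2(\Gamma^0(t))}+\|v^0(t)\|^2_{L_2(\de\Omega)}\Bigr).
\end{equation}
\end{cor}

For $\alpha_1=\alpha_2$, Corollary \ref{cor:eul} says that Leray-Hopf solutions issued from an analytic vortex sheet converge to the inviscid sheet. For $\alpha_1\ne\alpha_2$, the heavy fluid may lie on top. For $\Gamma=\emptyset$, we obtain the inviscid limit with no-slip condition in bounded analytic domains of $\R^2$ and $\R^3$, with no compatibility condition on the data. The result is local in time, as is the theory of \eqref{euler}. It does not cover vacuum, and we do not identify the profile of the viscous layer.

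\medbreak
The difficulty is that the shear, of size $\mu^{-1/2}$, sits on an unknown and unstable surface. In \eqref{sys:V}, however, normal derivatives of $V$ occur only in terms carrying the factor $\mu$. We write $V=V^0+W$, where $V^0$ is the inviscid solution, and measure $W$ in $L_2$ based norms that are of order one on a layer of width $\sqrt{\mu t}$ and amplitude one. These norms obey product laws uniformly in $\mu$. The conormal derivatives lost in $\cR$ and $\cD$ are recovered by time integration, since the radius of analyticity is allowed to shrink. Maximal $L_2$ regularity for the Stokes system then closes a contraction argument. No Prandtl equation has to be solved and no Green function is needed.

Several ingredients have a history. Combining a change of variables with maximal regularity is the method of \cite{DM0}. Our coordinates are a geometric version of the semi-Lagrangian coordinates used for hydrostatic flows \cite{Bre}, and a foliation by material curves also underlies \cite{BP}. The shrinking radius comes from the abstract Cauchy-Kovalevskaya theorem \cite{Nis}, and the iterated commutators from \cite{Nel}. Conormal norms were used for inviscid limits in \cite{MR,WWZ}. For uniqueness we borrow the parameter trick of \cite{Ang} and the weighted volume of \cite{FH}.

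In Section \ref{s:stability}, we state two lemmas of estimates that are uniform in $\mu$, and deduce Theorem \ref{thm:main} and Corollary \ref{cor:eul} from them. The lemmas are proved in Section \ref{s:estimates}.

\smallbreak
{\bf Notation.} The norms of $L_p$ and $W^k_p$ are written $\|\cdot\|_p$ and $\|\cdot\|_{k,p}$. Derivatives of functions that jump across $\Gamma$ are taken in $\Omega'$. For conormal derivatives this makes no difference: if $f$ and $Z_jf$ are in $L_2(\Omega')$, then $Z_jf$ is also the distributional derivative in $\Omega$. To see this, multiply test functions by a cut-off $\chi(\psi/\delta)$ vanishing near $\Sigma$, and use $|Z_j\psi|\le C|\psi|$. The space $H$ is an algebra, embedded in $W^2_\infty(\Omega')$, and we put
$$
\|f\|_*:=\sup\Bigl\{\int_\Omega f\phi\,dy:\ \|\phi\|_H\le1\Bigr\}.
$$
We write $L_q^\times:=L_q((0,1);dt/t)$. If $\de\Omega=\emptyset$, then $H^1_0$ means $H^1$. Constants do not depend on $\mu$ unless we say so.

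\section{Stability and convergence under given uniform estimates}\label{s:stability}

The change of unknowns $(\vr,v,P)\mapsto(\vr,Tv,T^2P)(Tt,x)$ replaces $(v_0,g,\mu)$ by $(Tv_0,T^2g,T\mu)$. Taking $T$ small, it is thus enough to prove our statements on the time interval $[0,1]$ under the assumption
\begin{equation}\label{small}
\|v_0\|_{(r)}+|g|\le\delta,
\end{equation}
for some $\delta>0$ independent of $\mu$.

\subsection{The functional setting}

Fix $\mu\in(0,1]$. For $t\in(0,1]$, put $\ep:=\sqrt{\mu t}$ and
$$
\langle f\rangle_k:=\sum_{j=0}^k\ep^{j-1/2}\|\nabla^jf\|_{L_2(\Omega')},\qquad|f|_k:=\langle f\rangle_k+\ep^{-1}\|f\|_*,\qquad k=0,1,2.
$$
These quantities are of order one for $f=e^{-|\psi|/\ep}$. The term $\|f\|_*$ will give the rate $\mu^{1/2}$ for the interface. Let
$$
\tau(t):=\tau_0e^{-\sqrt t},\qquad\kappa_I:=\frac{(|I|+1)^2}{|I|!},
$$
where $\tau_0\le\min(1,r/2)$ is a small constant. For $b\in\R$ and $q\in\{2,\infty\}$, we define Banach spaces by the norms
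$$
\|f\|_{\cO}:=\sum_I\kappa_I\bigl\|\tau^{|I|}\|Z^If\|_H\bigr\|_{L_\infty^\times},\qquad
\|f\|_{\cE^{q,k}_b}:=\sum_I\kappa_I\bigl\|t^b\tau^{|I|}|Z^If|_k\bigr\|_{L_q^\times},
$$
and we set
$$
\cB_b:=\cE_b^{\infty,1}\cap\cE_b^{2,2},\qquad\cY_b:=\cE_b^{2,0}.
$$
The space $\cO$ will contain the inviscid flow, $\cB_b$ the viscous correction and $\cY_b$ the source terms. The last two increase with $b$, and $\cB_b\subset\cY_b$. Note that
\begin{equation}\label{L2}
\|f(t)\|_2\le\mu^{1/4}t^{1/8}\|f\|_{\cB_{1/8}},\qquad\|\nabla f(t)\|_2\le\mu^{-1/4}t^{-3/8}\|f\|_{\cB_{1/8}}.
\end{equation}

Only finitely many analytic functions of $(y,\Theta)$ will occur. We fix a complex neighborhood $\cU$ of $\overline\Omega$ such that they are all holomorphic and bounded for $y\in\cU$ and small complex $\Theta$.

The next two lemmas hold for $\tau_0$ small enough, \emph{uniformly in} $\mu\in(0,1]$.

\begin{lem}\label{l:calculus}
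\begin{enumerate}
\item[(a)] The product is bounded from $\cO\times\cO$ to $\cO$, from $\cO\times\cE_b^{q,k}$ to $\cE_b^{q,k}$, and as a map
$$
\cB_b\times\cB_{b'}\to\cB_{b+b'},\qquad\cB_b\times\cY_{b'}\to\cY_{b+b'},\qquad\cE_b^{\infty,0}\times\cE_{b'}^{2,1}\to\cY_{b+b'}.
$$
\item[(b)] The operators $\ep\de_i$ are bounded from $\cE_b^{q,k+1}$ to $\cE_b^{q,k}$ for $k=0,1$, and from $\cO$ to $\cE_0^{\infty,1}\subset\cE_{1/8}^{2,1}$.
\item[(c)] The operators $\cT$ and $\cT Z_j$ are bounded on $\cO$, from $\cB_b$ to $\cB_{b-1/2}$ if $b<1/4$, and from $\cY_b$ to $\cY_{b-1/2}$ if $b<5/4$.
\item[(d)] We have $\|f\|_\infty\le C\sum_{|K|\le2}|Z^Kf|_1$. If $\phi=\phi(y)$ is holomorphic in $\cU$, then $\|\phi\|_\cO\le C\sup_\cU|\phi|$.
\end{enumerate}
\end{lem}

For a vector field $f\in L_2$, let $\Pi f$ be the unique $w\in\Ls$ such that $\vr_0w+\nabla p=f$ for some $p\in H^1(\Omega)$.

\begin{lem}\label{l:linear}
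\begin{enumerate}
\item[(a)] The operator $\Pi$ is bounded on $\cO$.
\item[(b)] Let $V^0$ take values in $\Ls$, with $V^0,V^0_t\in\cO$, and let $f\in\cY_{9/8}$. There is a unique $W\in\cB_{1/8}$ with $W_t\in\cY_{9/8}$ such that $V:=V^0+W$ satisfies, for a.e.\ $t$ and some $p(t)\in H^1(\Omega)$,
\begin{equation}\label{stokes}
\vr_0W_t-\mu\Delta V+\nabla p=f,\qquad V\in H^2(\Omega)\cap H^1_0\cap\Ls.
\end{equation}
Moreover, $Z^IV\in L_1(0,1;H^2(\Omega))$ for all $I$, and
$$
\|W\|_{\cB_{1/8}}+\|W_t\|_{\cY_{9/8}}\le C\bigl(\|f\|_{\cY_{9/8}}+\|V^0\|_\cO+\|V^0_t\|_\cO\bigr).
$$
\end{enumerate}
\end{lem}

We fix such a $\tau_0$ for the rest of this section.

\subsection{The fixed point argument}

Let $\bE$ be the Banach space of pairs $\bV=(V^0,W)$ with norm
$$
\|\bV\|_\bE:=\|V^0(0)\|_{(r)}+\|V^0_t\|_\cO+\|W\|_{\cB_{1/8}}+\|W_t\|_{\cY_{9/8}}.
$$
To such a pair we associate $V=V^0+W$ and $\Theta=\cT\cL V$. We compute $\cR(V)$ and $\cD(V)$ in $\Omega'$ from \eqref{RD} and \eqref{transport}, viewing $F$ as a function of $(y,\Theta)$. No constraint on $V$ is needed for that. Set
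$$
f^0(\bV):=\vr_0\cR(V^0),\qquad f^1(\bV):=\vr_0\bigl(\cR(V)-\cR(V^0)\bigr)+\mu\cD(V).
$$

\begin{lem}\label{l:nonlinear}
There is $R_0>0$, independent of $\mu$, such that for $R\le R_0$ the map $(f^0,f^1)$ is Lipschitz from the ball $\|\bV\|_\bE\le R$ to $\cO\times\cY_{9/8}$, with constant $C(R+|g|)$. Its value at $0$ is $(\vr_0g,0)$.
\end{lem}

\begin{proof}
We represent each quantity by a pair, made of its value for $V^0$ and of the remainder. Pairs are multiplied by the rule
$$
(f^0,f^1)(h^0,h^1)=(f^0h^0,\ f^0h^1+f^1h^0+f^1h^1).
$$
Let $b,b'\ge0$. By Lemma \ref{l:calculus}(a), multiplication by an element of $\cO\oplus\cB_b$ maps $\cO\oplus\cB_{b'}$ to $\cO\oplus\cB_{b+b'}$, and $\cO\oplus\cY_{b'}$ to $\cO\oplus\cY_{b+b'}$. In particular $\cO\oplus\cB_0$ is a Banach algebra.

Let $\bar Z$ stand for the identity or one of the $Z_j$. As $\tau_0\le r/2$, we have $\|\bar ZV^0(0)\|_\cO\le C\|V^0(0)\|_{(r)}$. Also $W(0)=0$ by \eqref{L2}. We apply Lemma \ref{l:calculus}(c) to
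$$
\bar ZV=\bar ZV^0(0)+\cT\bar ZV_t,\qquad\Theta=\cT\cL V,\qquad Z_j\Theta=\cT Z_j(\cL V).
$$
This shows that the following quantities are bounded linear functions of $\bV\in\bE$:
\begin{equation}\label{list}
\begin{gathered}
V\in\cO\oplus\cB_{1/8},\qquad\Theta\in\cO\oplus\cB_0,\\
V_t\in\cO\oplus\cY_{9/8},\qquad\bar ZV\in\cO\oplus\cY_{5/8},\qquad Z_j\Theta\in\cO\oplus\cY_{1/8}.
\end{gathered}
\end{equation}

Let $G$ denote any of our analytic functions of $(y,\Theta)$. Then $G=\sum_\beta G_\beta(y)\Theta^\beta$, with $\|G_\beta\|_\cO\le C^{|\beta|+1}$ by Lemma \ref{l:calculus}(d). So, if $R_0$ is small, $G$ is a bounded Lipschitz function of $\bV$ with values in $\cO\oplus\cB_0$.

We have $F=\Id$ at $\Theta=0$, and $\Theta_t=\cL V$. Omitting components, $\cR(V)$ is therefore a finite sum of terms
\begin{equation}\label{Rterms}
G\,g,\qquad G\,\Theta\,V_t,\qquad G\,V\,\bar ZV,\qquad G\,V\,V\,Z_j\Theta.
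\end{equation}
By \eqref{list}, they belong to $\cO\oplus\cY_b$ with $b=0$, $9/8$, $3/4$ and $3/8$, respectively.

Likewise, $t\mu\cD(V)=\ep^2\cD(V)$ is a finite sum of terms
$$
\ep^2\de^2(G\Theta V),\qquad G\Theta\;\ep^2\de^2(GV),\qquad G\;\ep\de(G\Theta)\;\ep\de(GV).
$$
By Lemma \ref{l:calculus}(b), $\ep\de$ maps $\cO\oplus\cB_0$ to $\cE_0^{\infty,0}$. It also maps $\cO\oplus\cB_{1/8}$ to $\cE_{1/8}^{2,1}$, and the latter space to $\cY_{1/8}$. Hence these terms are in $\cY_{1/8}$, which means that $\mu\cD(V)\in\cY_{9/8}$.

Apart from $Gg$, each term contains at least two factors from \eqref{list}. Since $\vr_0\in\cO$, the Lipschitz bound follows.
\end{proof}

Define $\Psi(\bV)=(\hat V^0,\hat W)$ as follows: $\hat V^0:=v_0+\cT\Pi f^0(\bV)$, and $\hat W$ is the solution given by Lemma \ref{l:linear}(b) for the data $(\hat V^0,f^1(\bV))$. By Lemmas \ref{l:linear} and \ref{l:nonlinear}, there is $R_1>0$ such that, if $|g|\le R_1$, the map $\Psi$ is $\frac12$-Lipschitz on the ball of radius $R_1$. Also $\|\Psi(0)\|_\bE\le C\delta$ by \eqref{small}. For small $\delta$, there is thus a unique fixed point in this ball, and
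\begin{equation}\label{fixed}
\|\bV\|_\bE\le C\delta.
\end{equation}
The equation for $V^0$ is closed and does not contain $\mu$. It is \eqref{sys:V} with $\mu=0$. Adding to it the equation for $W$, we see that $V=V^0+W$ solves \eqref{sys:V} with viscosity $\mu$.

Now let $\tilde\bV$, in the same ball, solve these two equations with $(v_0,g,\mu)$ replaced by $(\tilde v_0,\tilde g,\lambda\mu)$, where $\frac12\le\lambda\le1$. All norms are still those built with $\mu$. We move $(\lambda-1)\mu(\Delta\tilde V+\cD(\tilde V))$ to the source term. By the above proof, its norm in $\cY_{9/8}$ is at most $C(1-\lambda)$. The contraction property then gives
\begin{equation}\label{stab}
\|\bV-\tilde\bV\|_\bE\le C\bigl(\|v_0-\tilde v_0\|_{(r)}+|g-\tilde g|+1-\lambda\bigr).
\end{equation}

We apply this to $\tilde\bV(t):=\lambda\bV(\lambda t)$, which corresponds to $(\lambda v_0,\lambda^2g,\lambda\mu)$. Since $\tau(t)\le\tau(\lambda t)$ and all other weights are powers of $t$, we have $\|\tilde\bV\|_\bE\le C\delta\le R_1$, after decreasing $\delta$. By \eqref{stab} and Lemma \ref{l:calculus}(d),
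$$
\|V(t)-\lambda V(\lambda t)\|_\infty\le C(1-\lambda)t^{-1/8}.
$$
We divide by $1-\lambda$ and let $\lambda\to1$. As $\|V(t)\|_\infty\le Ct^{-1/8}$, we get
\begin{equation}\label{Vt}
\|V_t(t)\|_\infty\le Ct^{-9/8}.
\end{equation}

\subsection{Return to Eulerian coordinates}

Both $V$ and $V^0$ take values in $\Ls$. So, for each of them, $\Theta=(\theta,\nabla\theta)$ in $\Omega$ and $\theta=0$ on $\de\Omega$. Furthermore $\|\Theta\|_\infty\le C\delta$. Extended by zero outside $\Omega$, the displacement $\eta N$ is thus $\frac12$-Lipschitz on $\T^d$ if $\delta$ is small. It follows that $X^\mu(t)$ and $X^0(t)$ are bi-Lipschitz homeomorphisms of $\Omega$. We define
$$
\vr=\vr_0\circ X^{-1},\qquad v=(J^{-1}FV)\circ X^{-1},\qquad P=Q\circ X^{-1}.
$$
By \eqref{c}, the surface $X(t,\Gamma)$ moves with normal speed $v\cdot n$.

For $\mu=0$, the computation leading to \eqref{sys:V} may be reversed in each phase. Since $v\in\Ls$ and $P\in H^1(\Omega)$, we obtain a solution of \eqref{euler}.

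For $\mu>0$, all $Z^IV$ are in $L_1(0,1;H^2(\Omega))$. By Lemma \ref{l:calculus}(b) and (d), $t^{5/8}\|\nabla Z^IV\|_\infty\in L_2^\times$, so they are also in $L_1(0,1;W^1_\infty)$. Hence $\Theta\in L_\infty(0,1;H^2(\Omega)\cap W^1_\infty)$, and $\cD(V)$ has no singular part on $\Gamma$. We thus obtain a solution of \eqref{sys}--\eqref{ic}. From \eqref{L2}, \eqref{Rterms} and \eqref{Vt}, it satisfies
\begin{equation}\label{reg}
\begin{gathered}
v\in L_2(0,1;H^1_0)\cap L_1(0,1;H^2\cap W^1_\infty),\qquad v_t\in L_1(0,1;L_2),\\
\|(v_t+v\cdot\nabla v)(t)\|_\infty\le Ct^{-9/8},
\end{gathered}
\end{equation}
where the norms in the first line depend on $\mu$. Testing with $v$ gives the energy equality.

By the proof of Lemma \ref{l:nonlinear}, the pairs
$$
(u^0,u^\mu-u^0)\in\cO\oplus\cB_{1/8},\qquad(\eta^0,\eta^\mu-\eta^0),\ (F^0,F^\mu-F^0)\in\cO\oplus\cB_0
$$
are bounded Lipschitz functions of $\bV$. Combining this with \eqref{fixed}, \eqref{stab}, \eqref{L2} and Lemma \ref{l:calculus}(d) gives (i), (ii) and the first inequality in (iii).

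For the second inequality, let $\vartheta:=\theta^\mu-\theta^0$. Since $(\vartheta,\nabla\vartheta)=\cT\cL W$ is bounded in $\cB_0$, we have
$$
\|Z^I\vartheta\|_*+\|\nabla Z^I\vartheta\|_*\le C_I\ep\qquad\text{for all }I.
$$
Given $\phi\in H^5(\Gamma)$, choose a vector field $\Xi\in H^5(A_1)$, vanishing near $\de\Omega$, with outer normal component $\phi$ on $\Gamma$ and norm at most $C\|\phi\|_{H^5(\Gamma)}$. Then
$$
\Bigl|\int_\Gamma\phi\,Z^I\vartheta\Bigr|=\Bigl|\int_{A_1}\bigl(\Xi\cdot\nabla Z^I\vartheta+Z^I\vartheta\,\div\Xi\bigr)\Bigr|\le C_I\ep\|\phi\|_{H^5(\Gamma)}.
$$
So every $Z^I\vartheta$ is $O(\ep)$ in $H^{-5}(\Gamma)$. The operator $\sum Z_{ij}^2$ is elliptic on $\Gamma$, whence $\|\vartheta\|_{C^k(\Gamma)}\le C_k\ep$. As $\eta$ is a smooth function of $(y,\theta)$, this proves (iii).

\begin{proof}[Proof of Corollary \ref{cor:eul}]
By (iv), which is proved below, we need only consider the solutions just constructed. Fix $t$, and let $B$ be the union over $j=1,2$ of the sets $X^\mu(A_j)\setminus X^0(A_j)$. The maps $X_s:=y+(s\eta^\mu+(1-s)\eta^0)N$, $0\le s\le1$, are homeomorphisms of $\Omega$. If $x\in B$, the path $s\mapsto X_s^{-1}(x)$ meets $\Gamma$. By (iii), $x$ then lies within $C\sqrt\mu$ of $\Gamma^0(t)$. Therefore $|B|\le C\sqrt\mu$, which is the bound for the density.

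The field $v^0$ is bounded, and Lipschitz on each $X^0(A_j)$. Hence
$$
\|v^\mu-v^0\|_2\le C\|u^\mu-v^0\circ X^\mu\|_2\le C\bigl(\|u^\mu-u^0\|_2+\|X^\mu-X^0\|_2+|B|^{1/2}\bigr)\le C\mu^{1/4}.
$$
The dissipation is bounded by means of (i), and \eqref{rate} follows.

Finally, $v^\mu\in H^1_0$, so $e:=v^0-v^\mu$ has the same jump and the same boundary values as $v^0$. By the trace inequality and (i), the parenthesis in \eqref{lower} is at most
$$
C\|e\|_2\|e\|_{H^1(\Omega\setminus\Gamma^0(t))}\le C\mu^{-1/4}t^{-3/8}\|e\|_2.\qedhere
$$
\end{proof}

\subsection{Comparison with weak solutions}

It remains to prove (iv). In this subsection constants may depend on $\mu$. Let $(\bar\vr,\bar v)$ be our solution and $\Gamma(t)$ its interface. Let $(\vr,v)$ be a finite energy weak solution with the same data, and put $w:=v-\bar v$.

By \eqref{reg}, we may test the momentum equation of $(\vr,v)$ with $\bar v$, its mass equation with $|\bar v|^2/2$, and the momentum equation of $(\bar\vr,\bar v)$ with $w$. Together with the energy inequality, this gives
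\begin{multline}\label{rel}
\frac12\|\sqrt\vr\,w(t)\|_2^2+\mu\int_0^t\|\nabla w\|_2^2\\
\le\int_0^t\!\!\int_\Omega\Bigl((\bar\vr-\vr)(\bar v_t+\bar v\cdot\nabla\bar v-g)-\vr\,w\cdot\nabla\bar v\Bigr)\cdot w.
\end{multline}
If $\alpha_1=\alpha_2$, Gronwall's lemma gives $w=0$. So we may assume that $\alpha_1>\alpha_2$.

Let $\phi$ be transported by $\bar v$, starting from the signed distance to $\Gamma$, positive in $A_1$. The flow of $\bar v$ is bi-Lipschitz. Hence $\nabla\phi$ is bounded and $|\phi|$ is comparable to $\dist(\cdot,\Gamma(t))$. Since $\alpha_2\le\vr\le\alpha_1$,
$$
m(t):=\int_\Omega(\bar\vr-\vr)\phi\,dx=\int_\Omega|\bar\vr-\vr|\,|\phi|\,dx.
$$
We claim that
\begin{equation}\label{slice}
\int_\Omega|\bar\vr-\vr|\,|w|\,dx\le Cm^{1/2}\ell,\qquad\ell:=\|w\|_2^{1/2}\|w\|_{1,2}^{1/2}.
\end{equation}
By (i), $\Gamma(t)$ has a tubular neighborhood of fixed width. Outside of it, \eqref{slice} is the Cauchy-Schwarz inequality. On each normal segment, with coordinate $z$, the boundedness of $\bar\vr-\vr$ gives
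$$
\Bigl(\int|\bar\vr-\vr|\,dz\Bigr)^2\le C\int|\bar\vr-\vr|\,|z|\,dz,
$$
while $\sup_z|w|^2\le C\|w\|_{L_2(dz)}\|w\|_{H^1(dz)}$. Integration over $\Gamma(t)$ proves the claim.

As $\bar\vr\nabla\phi=\nabla(\bar\vr\phi)$ is orthogonal to $w$, the mass equations yield
$$
m'=-\int_\Omega\vr\,w\cdot\nabla\phi=\int_\Omega(\bar\vr-\vr)\,w\cdot\nabla\phi\le Cm^{1/2}\ell.
$$
Let $E(t):=\|w\|^2_{L_\infty(0,t;L_2)}+\|w\|^2_{L_2(0,t;H^1)}$. Then $\|\ell\|_{L_4(0,t)}\le E(t)^{1/2}$, and so
$$
m(t)^{1/2}\le C\int_0^t\ell\le Ct^{3/4}E(t)^{1/2}.
$$
By \eqref{reg}, \eqref{slice} and H\"older's inequality, the term with $\bar\vr-\vr$ in \eqref{rel} is at most
$$
C\int_0^ts^{-3/8}E^{1/2}\ell\,ds\le C\Bigl(\int_0^ts^{-1/2}E^{2/3}ds\Bigr)^{3/4}E(t)^{1/2}\le C\Bigl(\int_0^ts^{-1/2}E\,ds\Bigr)^{1/2}E(t)^{1/2}.
$$
We conclude that
$$
E(t)\le C\int_0^t\bigl(s^{-1/2}+\|\nabla\bar v\|_\infty\bigr)E\,ds.
$$
Thus $E=0$ and $m=0$. Theorem \ref{thm:main} is proved, given Lemmas \ref{l:calculus} and \ref{l:linear}.

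\section{Uniform estimates}\label{s:estimates}

This section is devoted to Lemmas \ref{l:calculus} and \ref{l:linear}. Each estimate is first established without conormal derivatives, then summed over all words.

\subsection{Iterated commutators}

To $Z_j=\zeta\cdot\nabla$ we associate two Lie derivatives, acting on vector fields:
$$
Z_j^\flat f:=\zeta\cdot\nabla f+\sum_lf_l\nabla\zeta_l,\qquad Z_j^\sharp w:=\zeta\cdot\nabla w-w\cdot\nabla\zeta+(\div\zeta)w.
$$
We have $Z_j^\flat\nabla p=\nabla Z_jp$. As $\zeta$ is tangent to $\Sigma$, we also have $\int_\Omega Z_j^\sharp w\cdot f=-\int_\Omega w\cdot Z_j^\flat f$ for $w,f\in H^1(\Omega')$. Consequently,
\begin{equation}\label{lie}
Z_j^\sharp\ \text{ maps }\ \Ls\cap H^1(\Omega')\ \text{ to }\ \Ls,\quad\text{and }\ H^2(\Omega)\cap H^1_0\ \text{ to }\ H^1_0.
\end{equation}

Let $(Z'_j)$ and $(Z''_j)$ be any two of the families $(Z_j)$, $(Z_j^\flat)$, $(Z_j^\sharp)$, possibly the same. Let $L$ be one of the operators $\Id$, $\de_i$, $\Delta$. Define $L_\emptyset:=L$ and $L_{jI}:=Z'_jL_I-L_IZ''_j$. By induction,
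\begin{equation}\label{leibniz}
(Z')^IL=\sum_{I=I'\sqcup I''}L_{I'}(Z'')^{I''},
\end{equation}
where the sum runs over the $2^{|I|}$ ways of splitting $I$ into two ordered subwords.

The principal parts of $Z'_j$ and $Z''_j$ are scalar and equal, so the order of $L_I$ does not exceed that of $L$. The coefficients of $L_{jI}$ are obtained from those of $L_I$ by a fixed first order operator with holomorphic coefficients. We apply the Cauchy estimate $m=|I|$ times, shrinking the complex neighborhood each time by a fixed multiple of $1/m$. Since $m^m\le e^mm!$, the coefficients of $L_I$ have norm at most $C_1^{m+1}m!$ in $H$. The same argument gives $\|Z^I\phi\|_H\le C_1^{m+1}m!\sup_\cU|\phi|$, hence the second part of Lemma \ref{l:calculus}(d).

A given pair $(I',I'')$ arises from $\binom{|I'|+|I''|}{|I'|}$ splittings, and $|I|+1\le(|I'|+1)(|I''|+1)$. Therefore, if $2n_0C_1\tau_0\le1$, then for all $m$ and all nonnegative numbers $w_I$,
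\begin{equation}\label{sum}
\sum_{|I|\le m}\kappa_I\sum_{\substack{I=I'\sqcup I''\\I'\ne\emptyset}}C_1^{|I'|+1}|I'|!\,\tau_0^{|I'|}w_{I''}\le C\tau_0\sum_{|I|\le m}\kappa_Iw_I,
\end{equation}
with $C$ independent of $\tau_0$ and $m$.

Since $H$ is an algebra embedded in $W^2_\infty(\Omega')$, we have
\begin{equation}\label{mult}
|\phi f|_k\le C\|\phi\|_H|f|_k,\qquad k=0,1,2.
\end{equation}
Taking $L=\Id$ in \eqref{leibniz} and using \eqref{sum}, we see that replacing $Z$ by $Z^\flat$ or $Z^\sharp$ in the definition of $\cO$ or $\cE_b^{q,k}$ gives an equivalent norm.

\subsection{Products and integration in time}

Here we complete the proof of Lemma \ref{l:calculus}. For $0<|z|\le z_0$ with $z_0$ small, the level sets $\Sigma_z:=\{\psi=z\}\cap\Omega$ are uniformly smooth compact manifolds of dimension at most two. The trace inequality gives
\begin{equation}\label{trace}
\|f\|_{L_2(\Sigma_z)}\le C\|f\|_2^{1/2}\|f\|_{H^1(\Omega')}^{1/2}\le C\langle f\rangle_1,
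\end{equation}
and the same holds on $\de A_1$ and $\de A_2$. Integrating by parts in $A_1$ and $A_2$, we deduce
\begin{equation}\label{dual}
\|\nabla f\|_*\le C\langle f\rangle_1.
\end{equation}
Thus $|\ep\nabla f|_k\le C|f|_{k+1}$ for $k=0,1$. Clearly also $|\ep\phi|_1+|\ep\nabla\phi|_1\le C\|\phi\|_H$. Part (b) now follows from \eqref{leibniz} with $L=\de_i$, \eqref{sum} and \eqref{mult}.

\smallbreak
Let a superscript $+$ on a norm mean that it is summed over all $Z^Kf$ with $|K|\le2$. The fields $Z_{ij}$ span the tangent spaces of $\Sigma_z$, so that
$$
\|f\|_{L_\infty(\Sigma_z)}\le C\|f\|^+_{L_2(\Sigma_z)}.
$$
Away from $\Sigma$, the conormal fields span all directions, and $|f|\le C\|f\|_2^+$ on $\{|\psi|\ge z_0\}$. With \eqref{trace} and the coarea formula, we obtain
$$
\|h\|_\infty\le C|h|_1^+,\qquad\|fh\|_2\le C\min\bigl(\|f\|_2|h|_1^+,\ \|f\|_2^+|h|_1\bigr).
$$
This completes (d). Moreover, $\|fh\|_*\le C\|fh\|_1\le C\ep|f|_0|h|_0$. By the Leibniz rule, we arrive at
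\begin{equation}\label{prod}
|fh|_0\lesssim|f|_0|h|_1,\qquad|fh|_1\lesssim|f|_1|h|_1,\qquad|fh|_2\lesssim|f|_2|h|_1+|f|_1|h|_2.
\end{equation}
Here $\lesssim$ means that the inequality holds, up to a constant, once a superscript $+$ is put on the norms of $f$ or on the norms of $h$, at our choice.

We apply \eqref{prod} and H\"older's inequality in time to each term of
$$
\tau^{|I|}Z^I(fh)=\sum_{I=I'\sqcup I''}\bigl(\tau^{|I'|}Z^{I'}f\bigr)\bigl(\tau^{|I''|}Z^{I''}h\bigr),
$$
putting the $+$ on the factor with the shorter word. If this word is $I''$, say, then
$$
\kappa_I\binom{|I|}{|I'|}\le\frac{4\kappa_{I'}}{|I''|!},\qquad\text{and}\qquad\frac{\tau^{|I''|}}{|I''|!}\le\Bigl(\frac e{\tau_0}\Bigr)^2\kappa_{KI''}\,\tau^{|KI''|}\quad\text{for }|K|\le2.
$$
Summing over $I'$ and $I''$ gives the last three product laws in (a). The first two follow in the same way from \eqref{mult} and the algebra property of $H$.

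\smallbreak
For (c), we claim that if $\gamma<1$, $q\in\{2,\infty\}$ and $m\ge0$, then all scalar functions $h$ of time satisfy
\begin{equation}\label{CK}
(m+1)\bigl\|t^{\gamma-1/2}e^{-m\sqrt t}\,\cT h\bigr\|_{L_q^\times}\le C_\gamma\bigl\|t^\gamma e^{-m\sqrt t}h\bigr\|_{L_q^\times}.
\end{equation}
Indeed, the corresponding kernel with respect to $ds/s$ is
$$
(m+1)\sqrt t\,(s/t)^{1-\gamma}e^{-m(\sqrt t-\sqrt s)},\qquad0<s<t<1.
$$
For $s\le t/4$, it is at most $C(s/t)^{1-\gamma}$. On the region $s\ge t/4$, its integrals with respect to $ds/s$ and to $dt/t$ are at most $4(m+1)\int_0^1e^{-mx}dx\le8$. So \eqref{CK} follows from Schur's test.

Since $\ep=\sqrt{\mu t}$, our norms are sums of time independent norms in $y$, multiplied by powers $t^\gamma$. The largest exponent is $0$ for $\cO$, $b+3/4$ for $\cB_b$, and $b-1/4$ for $\cY_b$. In the cases listed in (c), it is smaller than $1$. We apply \eqref{CK} with $m=|I|$ to $Z^I\cT Z_jf=\cT Z^{Ij}f$, and use
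$$
\frac{\kappa_I\,\tau^{|I|}}{|I|+1}\le\frac e{\tau_0}\,\kappa_{Ij}\,\tau^{|I|+1}.
$$
This proves (c) for $\cT Z_j$. For $\cT$, inequality \eqref{CK} applies directly. Lemma \ref{l:calculus} is proved.

\subsection{The Stokes system with a discontinuous background}

The pressure in the definition of $\Pi f$ is the variational solution of
$$
\int_\Omega\vr_0^{-1}\nabla p\cdot\nabla\phi=\int_\Omega\vr_0^{-1}f\cdot\nabla\phi\qquad\text{for all }\phi\in H^1(\Omega).
$$
The regularity theory of transmission and Neumann problems with smooth boundaries \cite[Chap.~4]{McL} gives $\|\nabla p\|_H\le C\|f\|_H$. Furthermore $\Pi$ is symmetric, because $\int\Pi f\cdot h=\int\vr_0\Pi f\cdot\Pi h$. Hence
\begin{equation}\label{Pi}
\|\Pi f\|_H\le C\|f\|_H,\qquad\|\Pi f\|_*\le C\|f\|_*.
\end{equation}

Let $\bA$ be the usual Stokes operator on $\Ls$, with domain $H^2(\Omega)\cap H^1_0\cap\Ls$. It is self-adjoint and nonnegative, and $\|\nabla^2h\|_2\le C\|\bA h\|_2$, see \cite{Tem}.

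\begin{lem}\label{l:base}
Let $V^0$ take values in $\Ls$, and assume that
$$
\sigma(t):=t^{9/8}|f|_0+t^{1/8}\bigl(\|V^0\|_H+\|V^0_t\|_H\bigr)
$$
belongs to $L_2^\times$. Then \eqref{stokes} has a solution such that, for every continuous positive nonincreasing function $\omega$ on $[0,1]$,
\begin{equation}\label{base}
\bigl\|\omega t^{1/8}|W|_1\bigr\|_{L_\infty^\times}+\bigl\|\omega t^{1/8}|W|_2\bigr\|_{L_2^\times}+\bigl\|\omega t^{9/8}|W_t|_0\bigr\|_{L_2^\times}\le C\|\omega\sigma\|_{L_2^\times},
\end{equation}
with $C$ independent of $\omega$ and $\mu$. We have $V\in L_1(0,1;H^2(\Omega))$. Moreover, $V$ is the only element of $L_1(0,1;H^1_0\cap\Ls)$ for which
\begin{equation}\label{integrated}
\vr_0(V-V^0)-\mu\Delta\cT V-\cT f\quad\text{is a gradient for a.e. }t.
\end{equation}
\end{lem}

\begin{proof}
It is enough to prove \eqref{base} with $\omega=1$ on every interval $(0,t_1)$, $t_1\le1$. Indeed, the supremum is then handled by the monotonicity of $\omega$. For the integrals, we write $\omega^2$ as a positive superposition of the functions $\chi_{(0,t_1)}$. Note also that, by differentiating $t^{1/4}\|V^0\|_H^2$,
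$$
t_1^{1/4}\|V^0(t_1)\|_H^2\le C\int_0^{t_1}\sigma^2\,\frac{dt}t.
$$

\smallbreak\noindent\emph{Step 1: smoothing the background.}
Let $S:=(1+\ep^2\bA)^{-1}$. For $\phi\in\Ls\cap H$, put $h:=S\phi$. Then $h-\phi=-\ep^2\bA h$, so that $\ep^2\|\nabla^2h\|_2\le C\|h-\phi\|_2$. Taking the scalar product with $h-\phi$ and using \eqref{dual}, we get
\begin{align*}
\|h-\phi\|_2^2+\ep^2\|\nabla h\|_2^2&=-\ep^2\int_\Omega\Delta h\cdot\phi\le C\ep^2\langle\nabla h\rangle_1\|\phi\|_H\\
&\le C\ep^{1/2}\bigl(\|h-\phi\|_2+\ep\|\nabla h\|_2\bigr)\|\phi\|_H.
\end{align*}
Therefore $\langle S\phi-\phi\rangle_2\le C\|\phi\|_H$.

Set $W^a:=(S-1)V^0$. Since $tS_t=S(S-1)$, we have $tW^a_t=t(S-1)V^0_t+SW^a$. As $S$ is a contraction on $\Ls$, this gives
\begin{equation}\label{Wa}
\langle W^a\rangle_2+t\langle W^a_t\rangle_0+t\langle\mu\Delta SV^0\rangle_0\le C\bigl(\|V^0\|_H+\|V^0_t\|_H\bigr).
\end{equation}

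\smallbreak\noindent\emph{Step 2: energy estimates.}
We look for $W=W^a+w$, where $w$ takes values in the domain of $\bA$, vanishes at $t=0$ and solves
$$
\vr_0w_t-\mu\Delta w+\nabla p=\tilde f:=f-\vr_0W^a_t+\mu\Delta SV^0.
$$
By \eqref{Wa}, $t^{7/8}\|\tilde f\|_2\le C\mu^{1/4}\sigma$. Assume first that $\tilde f$ vanishes near $t=0$. The Galerkin method then gives a solution with $w_t,\nabla^2w\in L_2(0,1;L_2)$, which also vanishes near $t=0$. Testing with $t^{-1/4}w$ and with $t^{3/4}w_t$, we obtain
\begin{gather*}
\frac d{dt}\bigl(t^{-1/4}\|\sqrt{\vr_0}\,w\|_2^2\bigr)+\frac18t^{-5/4}\|\sqrt{\vr_0}\,w\|_2^2+2\mu t^{-1/4}\|\nabla w\|_2^2\le Ct^{3/4}\|\tilde f\|_2^2,\\
\frac d{dt}\bigl(\mu t^{3/4}\|\nabla w\|_2^2\bigr)+t^{3/4}\|\sqrt{\vr_0}\,w_t\|_2^2\le\mu t^{-1/4}\|\nabla w\|_2^2+Ct^{3/4}\|\tilde f\|_2^2.
\end{gather*}
In addition, $\mu\|\nabla^2w\|_2\le C(\|w_t\|_2+\|\tilde f\|_2)$. We add the two inequalities, integrate in time and divide by $\sqrt\mu$. The result is
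$$
t_1^{1/4}\langle w(t_1)\rangle_1^2+\int_0^{t_1}\bigl(t^{1/4}\langle w\rangle_2^2+t^{9/4}\langle w_t\rangle_0^2\bigr)\frac{dt}t\le\frac C{\sqrt\mu}\int_0^{t_1}t^{7/4}\|\tilde f\|_2^2\,\frac{dt}t.
$$
General $\tilde f$ are reached by truncation in time. With \eqref{Wa}, this proves \eqref{base} with $\langle\cdot\rangle_k$ in place of $|\cdot|_k$. In particular, $t^{7/8}(\|V\|_{H^2(\Omega)}+\|W_t\|_2)$ is in $L_2^\times$. Hence $V\in L_1(0,1;H^2(\Omega))$, $W_t\in L_1(0,1;L_2)$, and \eqref{integrated} holds.

\smallbreak\noindent\emph{Step 3: the dual norm.}
We have $W_t=\Pi(f+\mu\Delta V)$. By \eqref{Pi} and \eqref{dual},
$$
t\ep^{-1}\|W_t\|_*\le C\bigl(t|f|_0+\langle\ep\nabla V\rangle_1\bigr)\le C\bigl(t|f|_0+\langle W\rangle_2+\|V^0\|_H\bigr).
$$
This bounds $\mu^{-1/2}t^{5/8}\|W_t\|_*$ in $L_2^\times$. Since $W=\cT W_t$, the Hardy and Cauchy-Schwarz inequalities then bound
$$
t^{1/8}\ep^{-1}\|W\|_*=\mu^{-1/2}t^{-3/8}\|W\|_*
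$$
in $L_2^\times$ and in $L_\infty^\times$. All these bounds hold on each interval $(0,t_1)$, and \eqref{base} follows.

\smallbreak\noindent\emph{Step 4: uniqueness.}
If $D$ is the difference of two solutions of \eqref{integrated}, then $\vr_0D-\mu\Delta\cT D$ is a gradient. Testing with $\cT D\in H^1_0\cap\Ls$ gives $\frac d{dt}\|\sqrt{\vr_0}\,\cT D\|_2^2\le0$. So $D=0$.
\end{proof}

\subsection{Propagation of conormal analyticity}

We can now prove Lemma \ref{l:linear}. We use \eqref{leibniz} with $Z'=Z^\flat$ and $Z''=Z^\sharp$. For a velocity field $w$, we write $w^{(I)}:=(Z^\sharp)^Iw$.

For (a), let $w=\Pi f$ and apply $(Z^\flat)^I$ to $\vr_0w+\nabla p=f$. Conormal derivatives commute with multiplication by $\vr_0$, and $Z^\flat$ preserves gradients. By \eqref{lie}, \eqref{Pi} and induction on $|I|$, we find that $w^{(I)}\in H$ and
$$
w^{(I)}=\Pi\Bigl((Z^\flat)^If-\vr_0\sum_{I'\ne\emptyset}\Id_{I'}w^{(I'')}\Bigr).
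$$
We multiply by $\kappa_I\tau^{|I|}$, take the norm in $L_\infty(0,1;H)$ and sum over $|I|\le m$. By \eqref{sum}, the commutators contribute at most $C\tau_0$ times the left-hand side. They are absorbed if $\tau_0$ is small, and we let $m\to\infty$.

For (b), let $W$ be given by Lemma \ref{l:base}. We claim that $W^{(I)}$ is the solution given by that lemma for the background $(V^0)^{(I)}$ and the source
$$
f_I:=(Z^\flat)^If-\sum_{I'\ne\emptyset}\bigl(\vr_0\,\Id_{I'}W_t^{(I'')}-\mu\Delta_{I'}V^{(I'')}\bigr).
$$
Assume this for all words shorter than $I$. By \eqref{mult} and \eqref{dual},
\begin{multline}\label{comm}
t\,\bigl|\vr_0\,\Id_{I'}W_t^{(I'')}-\mu\Delta_{I'}V^{(I'')}\bigr|_0\\
\le C\,C_1^{|I'|+1}|I'|!\,\bigl(t|W_t^{(I'')}|_0+|W^{(I'')}|_2+\|(V^0)^{(I'')}\|_H\bigr).
\end{multline}
So $f_I$ is an admissible source. By \eqref{lie} and the induction hypothesis, $V^{(I)}$ belongs to $L_1(0,1;H^1_0\cap\Ls)$. Applying $(Z^\flat)^I$ to \eqref{integrated} in the sense of distributions shows that $V^{(I)}$ satisfies \eqref{integrated} with the data $((V^0)^{(I)},f_I)$. The claim follows from the uniqueness part of Lemma \ref{l:base}. In particular, all $Z^IV$ are in $L_1(0,1;H^2(\Omega))$.

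Let $w_I$ denote the left-hand side of \eqref{base} for $W^{(I)}$ and the weight $\omega=\tau^{|I|}$. From \eqref{base}, \eqref{comm} and \eqref{sum}, we get
$$
\sum_{|I|\le m}\kappa_Iw_I\le C\bigl(\|f\|_{\cY_{9/8}}+\|V^0\|_\cO+\|V^0_t\|_\cO\bigr)+C\tau_0\sum_{|I|\le m}\kappa_Iw_I,
$$
where $C$ does not depend on $m$, $\mu$ or $\tau_0$. We choose $\tau_0$ so that $C\tau_0\le1/2$ and let $m\to\infty$. This gives the estimate in Lemma \ref{l:linear}(b). Uniqueness is contained in Lemma \ref{l:base}. \qed

\end{document}
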